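\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{maintheo}{Theorem}
\renewcommand{\themaintheo}{\Alph{maintheo}}
\newtheorem{maincor}[maintheo]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\av}{\mathop{\mathrm{av}}\nolimits}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Weyl curvature and lower Ricci bounds]{Collapsing with bounded Weyl curvature\\ and Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed manifold of dimension $n\geq4$ with a lower bound on the Ricci curvature and upper bounds on the diameter and on the $L^Q$ average of the Weyl tensor, $Q>n/2$. Nothing is assumed about the volume. We prove that the manifold is diffeomorphic to a spherical space form or to a quotient of $\R\times\Sp^{n-1}$, or else carries a metric of bounded sectional curvature that is at most a fixed multiple of the given one. In particular its Betti numbers are bounded. It also follows that the almost conformally flat manifolds of almost nonnegative Ricci curvature are exactly these two families and the infranilmanifolds. This extends Gromov's almost flat manifold theorem, and is a stable form of the classification of closed conformally flat manifolds with nonnegative Ricci curvature.
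\end{abstract}

\maketitle

This paper concerns manifolds whose Ricci curvature is bounded below and whose Weyl tensor $W$ is under control. The case $W=0$, $\Ric\geq0$ is understood. Following M.~H.~Noronha \cite{No} and S.~Zhu \cite{Zh}, G.~Carron and M.~Herzlich \cite{CH} proved that a complete conformally flat manifold with nonnegative Ricci curvature is flat, or locally isometric to a cylinder $\R\times\Sp^{n-1}$, or conformal to $\R^n$ or to a spherical space form. It is natural to ask how much of this rigidity survives when the two curvature conditions are relaxed to bounds.

Two theorems of M.~Gromov indicate what can be hoped for without a lower bound on the volume. A closed manifold on which $|\sec|\diam^2$ is small is an infranilmanifold \cite{Gr1,Ru}, and a lower bound on $\sec\cdot\diam^2$ bounds the Betti numbers \cite{Gr2}. Both fail for Ricci curvature. Their known extensions assume another form of local control, such as a bound on the conjugate radius \cite{DWY}, on a weak harmonic norm \cite{PWY}, on the geometry of covering spaces \cite{HKRX}, on the sectional curvature from above \cite{Ka}, or on the full curvature tensor weighted by the Sobolev constant \cite{CWY}. The Betti number estimates of \cite{HW} involve the Weyl tensor together with an intermediate Ricci curvature. The finiteness theorems of \cite{AC,JW} need a lower volume bound and an integral bound on the full curvature tensor.

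We show that a bound on the Weyl tensor alone is enough. Write $\av_E$ for the average over $E$, and $\|W\|_Q=(\av_M|W|^Q)^{1/Q}$, so that $\|W\|_Q\leq\sup|W|$. Manifolds are connected.

\begin{maintheo}\label{A}
Given $n\geq4$, $Q>n/2$ and $D>0$, there is a constant $C$ with the following property. If $(M^n,g)$ is closed and
\[
\Ric\geq-(n-1),\qquad \|W\|_Q\leq1,\qquad \diam M\leq D,
\]
then at least one of the following holds:

{\upshape1.} $M$ is diffeomorphic to a spherical space form;

{\upshape2.} $M$ is diffeomorphic to an isometric quotient of $\R\times\Sp^{n-1}$;

{\upshape3.} $M$ carries a smooth metric $g'$ with $|\sec_{g'}|\leq1$ and $g'\leq Cg$.
\end{maintheo}

Take $D=1$ and let the diameter be very small. Then $g'$ is almost flat, and the Gromov--Ruh theorem gives the following.

\begin{maintheo}\label{B}
Given $n\geq4$ and $Q>n/2$, there is $\eps>0$ such that a closed $n$-manifold with
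\[
\Ric\cdot\diam^2\geq-\eps,\qquad \|W\|_Q\cdot\diam^2\leq\eps
\]
is diffeomorphic to a spherical space form, to an isometric quotient of $\R\times\Sp^{n-1}$, or to an infranilmanifold.
\end{maintheo}

Conversely, every closed manifold in this list has such metrics for every $\eps$. When $W=0$, Theorem \ref{B} follows from \cite{KW} and \cite{Go}, but that argument needs an actual holonomy representation. Applying \cite{Gr2} to $g'$, or to the standard metric in the first two cases, we also obtain:

\begin{maincor}\label{C}
Under the assumptions of Theorem \ref{A}, the sum of the Betti numbers of $M$ over any field is bounded in terms of $n$, $Q$ and $D$.
\end{maincor}

Thus the manifolds that satisfy the assumptions of Theorem \ref{A} are, up to a change of constants, those with bounded sectional curvature and diameter. The topological consequences of collapsing theory apply to them. The metric $g$ itself may have sectional curvatures that are very large of either sign.

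The proof is a blow-up argument modelled on Anderson's \cite{An}, carried out modulo conformal changes. The limits are conformally flat pseudogroups, in the spirit of \cite{Lo}, with singular metrics of nonnegative Ricci curvature. In the appendix we extend the simply connected case of \cite{Zh,CH} to such metrics. For this we use the convexity behind the averaging argument of \cite{CH}, and the $n$-superharmonic functions of S.~Ma and J.~Qing \cite{MQ}. The ellipticity of the Weyl tensor in a suitable gauge is taken from \cite{LS}. Reverse H\"older inequalities for conformal factors go back to \cite{Ge} and were applied to compactness questions in \cite{ACT}. The propagation of necks follows the pattern of \cite{Ha}.

\section{Optimality of the statements}

The first two cases of Theorem \ref{A} cannot be absorbed in the third. Indeed $\Sp^n$ and $\Sp^1\times\Sp^{n-1}$ satisfy the assumptions with arbitrarily small diameter, and they are not almost flat.

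Neither curvature assumption can be removed. Connected sums of arbitrarily many copies of $\Sp^2\times\Sp^{n-2}$ have metrics with $\Ric>0$ \cite{ShY}. Connected sums of arbitrarily many copies of $\Sp^1\times\Sp^{n-1}$ have conformally flat metrics with $\Scal>0$ \cite{SY}. In dimension $4$ the exponent cannot be lowered below $n/2$: Ricci-flat metrics on the $K3$ surface that converge to $\mathbb T^4/\pm1$ have $\|W\|_Q\to0$ for every $Q<2$.

Finally, the assumptions do not bound the sectional curvature of $g$. The Schouten tensor of $e^{2w}\delta$, where $\delta$ is the Euclidean metric, is $S=-\partial^2w+dw\otimes dw-\frac12|dw|^2\delta$, and $\Ric=(n-2)S+(\operatorname{tr}S)\delta$. Fix $K>0$ and let $(\mu_j)=(-K,-K,4K,\dots,4K)$. Let $\chi$ be a cut-off function equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. On a flat torus put
\[
w=-\tfrac12\,\chi\big(L^{-1}\log|x|\big)\sum\mu_jx_j^2 .
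\]
As $L\to\infty$ we have $w\to0$ and $S=\chi\operatorname{diag}(\mu_j)+o(1)$. Hence $W=0$ and $\Ric\geq-o(1)$, while $-2K$ and $8K$ are sectional curvatures at the origin.

\section{Conformal charts and their limits}

Fix $n,Q,D$, and let $\M$ be the class of manifolds in Theorem \ref{A}. By H\"older's inequality we may assume $Q\leq n$. A constant is \emph{dimensional} if it depends only on $n$. We write $B_\rho$ for Euclidean balls about $0$, and $Z=\R\times\Sp^{n-1}$, with product metric $h_0$ and height function $t$. Our sign convention is $\Delta=\operatorname{div}\operatorname{grad}$. We pass to subsequences without comment.

A \emph{blow-up sequence} is a sequence $(M_i,g_i,x_i)$ with $(M_i,k_i^2g_i)\in\M$ and $k_i\to0$. It satisfies $\Ric\geq-(n-1)k_i^2$. For fixed $R$, the Bishop--Gromov inequality gives, uniformly in $x\in M_i$,
\begin{equation}\label{weyl}
\av_{B(x,R)}|W|^Q\leq C(R)\,k_i^{2Q-n}\longrightarrow0 .
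\end{equation}

If $g=e^{2w}h$ and $v=e^{-w}$, then
\begin{equation}\label{ric}
v\Ric_g=v\Ric_h+(n-2)\nabla^2v+\big(\Delta v-4(n-1)|d\sqrt v|^2\big)h .
\end{equation}
Let $h$ be smooth and conformally flat. We call $e^{2w}h$ a \emph{weak metric with $\Ric\geq0$} if $v$ is locally bounded, $\sqrt v\in H^1_{\rm loc}$, $e^w\in L^n_{\rm loc}$, and the right side of \eqref{ric} is a nonnegative distribution. This does not depend on the choice of $h$ in its conformal class. We always take the lower semicontinuous representative of $w$ (see the appendix).

\subsection*{Charts}
Let $p>n$ and $A\geq2$, and define $q$ by
\[
\frac1q=\frac1Q+\frac{2-n/Q}{p}.
\]
Then $n/2<q<n$ and $2q<p$. In particular $W^{2,q}\subset C^\alpha$ with $\alpha=2-n/q$, and $W^{1,q}$ embeds compactly in $L^{2q}$.

A \emph{$(p,A)$-chart of size $r$ at $x$} is a smooth immersion $\varphi:B_1\to M$ with $\varphi(0)=x$ and $\varphi^*g=e^{2w}h$, where:
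\begin{itemize}
\item[(C1)] $h$ is smooth and scalar-flat, the coordinates are $h$-harmonic, and $\sup|h-\delta|+\|\partial^2h\|_{L^q}\leq\frac1{10}$;
\item[(C2)] $\av_Be^{pw}\leq A^p\inf_Be^{pw}$ for every ball $B\subset B_1$;
\item[(C3)] $\|e^w\|_{L^p(B_1)}=r$.
\end{itemize}
Charts need not be injective. Restricting to concentric balls and rescaling gives charts of all smaller sizes. Let $r(x)\in(0,\infty]$ be the supremum of the sizes of the charts at $x$. On a given closed manifold it has a positive lower bound, since $g$ is smooth. By (C2) and Morrey's inequality,
\begin{equation}\label{holder}
\varphi^*g\geq c\,r^2\delta,\qquad d(y,y')\leq Cr|y-y'|^{1-n/p},
\end{equation}
where $d$ is the intrinsic distance of $\varphi^*g$ on any ball containing $y$ and $y'$.

If $\varphi(y)=\varphi'(y')$, there is a unique germ $\tau$ with $\varphi'\circ\tau=\varphi$ and $\tau(y)=y'$. We call it a \emph{transition}.

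\begin{lem}\label{trans}
If $y,y'\in\overline B_{3/4}$, then $\tau$ extends to an embedding of $B(y,c)$. Moreover $\tau^*h'=e^{2f}h$ with $f$ bounded in $C^2$, and $\tau$ is bounded in $W^{3,q}$. The constants depend only on $n,Q$, the parameters of the two charts and the ratio of their sizes.
\end{lem}

\begin{proof}
On any ball where it is defined, $\tau$ is a local isometry for the pull-backs of $g$. It is therefore uniformly H\"older, by \eqref{holder}. If the ball has radius at most $c$, then $\tau$ stays in $B_{7/8}$, extends continuously to the closed ball, and extends beyond it because $\varphi'$ is an immersion. The same holds for $\tau^{-1}$. After decreasing $c$, the map $\tau$ is thus an embedding of $B(y,2c)$, and $\tau(B(y,c))$ contains a ball of definite radius.

Both $h$ and $h'$ are scalar-flat, so $e^{(n-2)f/2}$ is $h$-harmonic. Harnack's inequality bounds the oscillation of $f$, and comparing volumes then bounds $f$. Schauder estimates bound $f$ in $C^2$. The bound on $\tau$ follows from
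\begin{equation}\label{chris}
\partial_j\partial_l\tau^a=\Gamma^b_{jl}(e^{2f}h)\,\partial_b\tau^a-\big(\Gamma^a_{bc}(h')\circ\tau\big)\,\partial_j\tau^b\,\partial_l\tau^c .
\end{equation}
\end{proof}

\begin{lem}\label{limchart}
Let $\varphi_i$ be charts of fixed size and parameters in a blow-up sequence. Then $h_i$ subconverges in $W^{2,q}_{\rm loc}$ to a smooth conformally flat metric $h$. Also $e^{w_i}\to e^w$ in $L^{p'}_{\rm loc}$ for every $p'<p$, and $e^{2w}h$ is a weak metric with $\Ric\geq0$.
\end{lem}

\begin{proof}
Fix $\rho<1$, and suppose that $z$ has $J$ preimages in $B_\rho$. By lifting geodesics, every point of a ball $B(z,c)$ has at least $J$ preimages in $B_1$. Hence
\begin{equation}\label{mult}
J\vol B(z,c)\leq\vol(B_1,\varphi_i^*g_i)\leq C .
\end{equation}
Together with \eqref{weyl} and volume doubling, this gives $\int_{B_\rho}|W|_{g_i}^Qe^{nw_i}\to0$. Since $|W(h_i)|_{h_i}=e^{2w_i}|W|_{g_i}$, H\"older's inequality and the choice of $q$ show that $W(h_i)\to0$ in $L^q_{\rm loc}$.

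The Weyl tensor, the scalar curvature and the derivative of the harmonic gauge condition form a system
\[
P(h_i)\,\partial^2h_i=F(h_i)(\partial h_i,\partial h_i)+(W(h_i),0,0),
\]
with $F$ quadratic. We check that the symbol of $P$ is injective. Take an orthonormal frame with $e_1=\xi$, and let $k$ be in the kernel. Up to a constant factor and the usual symmetries, the only nonzero components of the linearized curvature are $R_{1a1b}=k_{ab}$, with $a,b\geq2$. The Weyl part vanishes, so $R$ is the Kulkarni--Nomizu product of a symmetric tensor $S$ with the metric. Since $n-1\geq3$, restricting to $\xi^\perp$ gives $S_{ab}=0$. Hence $k_{ab}$ is a multiple of $\delta_{ab}$, and it vanishes because the scalar part does. The gauge condition then gives $k=0$.

We may assume that $h_i\to h$ weakly in $W^{2,q}$, and strongly in $C^0\cap W^{1,2q}$. The limit solves the system with $W=0$. It is smooth by elliptic regularity, and so it is conformally flat. Moreover $P(h_i)\partial^2(h_i-h)\to0$ in $L^q_{\rm loc}$. The Calder\'on--Zygmund estimate gives strong convergence.

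The functions $v_i=e^{-w_i}$ are bounded, and the right side of \eqref{ric} is at least $-(n-1)k_i^2e^{w_i}h_i$. Taking the trace and integrating against a cut-off function bounds $\sqrt{v_i}$ in $H^1_{\rm loc}$. So $v_i$ subconverges almost everywhere, and $e^{w_i}$ converges in $L^{p'}_{\rm loc}$. The inequality passes to the limit, because the term $|d\sqrt v|^2$ is lower semicontinuous and has the favourable sign.
\end{proof}

\subsection*{The developed limit}
Call a blow-up sequence \emph{regular} if for every $L$ there are $p,A,r$ such that, for large $i$, every point of $B(x_i,L)$ is the centre of a $(p,A)$-chart of size $r$. The exponents may depend on $L$; on a bounded set we use the smallest ones.

By volume doubling we can choose charts $\varphi_{i,j}$, $j\geq1$, with sizes and parameters independent of $i$, such that each $B(x_i,L)$ is covered by the sets $\varphi_{i,j}(B_{1/4})$ with $j\leq j(L)$. We take $\varphi_{i,1}$ centred at $x_i$. After a diagonal extraction:
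\begin{itemize}
\item Lemma \ref{limchart} applies for each $j$;
\item the functions $d(x_i,\varphi_{i,j}(\cdot))$ converge to a function $\ell$;
\item for each pair of indices, the set of transitions in Lemma \ref{trans} converges, in the Hausdorff sense for the $C^1$ topology.
\end{itemize}
The limits of transitions are conformal, hence smooth. By \eqref{chris}, $C^1$ convergence of transitions implies $W^{3,q}$ convergence. The germs of the limits form a pseudogroup $\Psi$ on a disjoint union $U$ of copies of $B_{1/2}$. It preserves $\ell$ and the weak metrics.

Consider all germs $\sigma$ of conformal maps from $U$ to $\Sp^n$, and identify $\sigma$ with $\sigma\circ\tau$ for $\tau\in\Psi$. Let $N$ be a connected component of the quotient, with base point $o$ over the centre of the first ball. A conformal immersion of one of the balls of $U$ into $\Sp^n$ defines a local diffeomorphism from that ball to the quotient, which we call a \emph{parametrization}.

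The space $N$ is Hausdorff. Indeed, by Lemma \ref{trans}, a sequence of germs in $\Psi$ whose sources and targets converge in $U$ has a subsequence that converges, on a ball of fixed radius, to an element of $\Psi$. So $N$ is a manifold. It has a conformal immersion into $\Sp^n$ and a weak metric $g_\infty$ with $\Ric\geq0$.

This metric is complete. In conformal coordinates $|d\ell|\leq e^w$ almost everywhere. By \eqref{H} in the appendix, the mollifications of $\ell$ have gradient at most $Ce^w$ at every point. Hence $\ell$ is bounded along any path of finite length. A point where $\ell<L$ is the image of a point of $\overline B_{1/4}$ under a parametrization of index at most $j(L)$, in which $g_\infty\geq c(L)\delta$. So a path of finite length converges.

By Proposition \ref{class}, $N$ is therefore one of the following:
\begin{itemize}
\item conformal to $\Sp^n$;
\item isometric to $(Z,a^2h_0)$, a \emph{cylinder of radius $a$};
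\item conformal to $\R^n$, with $o=0$.
\end{itemize}
In the last case we write $g_\infty=e^{2w}\delta$ and $\omega(\rho)=\inf_{B_\rho}e^w$. Then $\log\omega$ is concave and nonincreasing in $\log\rho$, and $\int^\infty\omega=\infty$. Its slope at infinity is denoted by $-m$, with $0\leq m\leq1$.

We now map $N$ back to $M_i$. An \emph{approximation} on an open set $V\subset N$ is a sequence of smooth maps $\Phi_i$ to $M_i$, defined on any compact subset of $V$ for large $i$, and locally of the form $\varphi_{i,j}\circ\sigma_i$, where $\sigma_i$ converges in $W^{3,q}$ to a local inverse of a parametrization. In conformal coordinates we then have
\[
\Phi_i^*g_i=e^{2w_i}h_i,\qquad h_i\to\delta\ \text{in }W^{2,q},\qquad e^{w_i}\to e^w\ \text{in }L^{p'},\quad n<p'<p .
\]
The lower bound on the scalar curvature says that $u_i=e^{(n-2)w_i/2}$ satisfies $\Delta_{h_i}u_i\leq V_iu_i$, with $V_i\to0$ in $L^q$. Divide $u_i$ by a solution of $\Delta_{h_i}z_i=V_iz_i$ that tends uniformly to $1$, and apply the weak Harnack inequality. This gives a dimensional $C$ such that, for large $i$ and all balls $B$ with $4B$ inside a fixed coordinate ball,
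\begin{equation}\label{Hi}
\av_{2B}e^{w_i}\leq C\inf_Be^{w_i}.
\end{equation}
It follows that, on compact sets and for large $i$, we have $\Phi_i^*g_i\geq ca^2h_0$ on a cylinder, and $e^{w_i(x)}\geq c\,\omega(2|x|)$ for $|x|\geq1$ on $\R^n$. Here $c$ is dimensional. These lower bounds are complete metrics. So paths of bounded length that start in the image of a compact set lift to a fixed compact set.

We also use the elementary bound
\begin{equation}\label{riesz}
d(y,y')\leq C\int e^{w_i(z)}\big(|z-y|^{1-n}+|z-y'|^{1-n}\big)\,dz,
\end{equation}
valid on a ball or on a spherical shell of fixed shape. Its right side converges uniformly, since $p'>n$.

\begin{lem}\label{approx}
{\upshape(i)} There is an approximation on all of $N$, with $\Phi_i(o)=x_i$.

{\upshape(ii)} Suppose that $\Phi_i(y_i)=\Phi_i(y_i')$, with $y_i,y_i'$ in a compact set. Then the germs $\theta_i$ with $\Phi_i\circ\theta_i=\Phi_i$ and $\theta_i(y_i)=y_i'$ extend to any compact set for large $i$. They subconverge in $W^{3,q}_{\rm loc}$ to an element of the group $\Gamma$ of conformal automorphisms of $N$ that preserve $g_\infty$.
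\end{lem}

\begin{proof}
Approximations exist locally. Let $\Phi_i,\Phi_i'$ be approximations on $V,V'$, where $V\cap V'$ is connected and simply connected. By the definition of $\Psi$, near one point of $V\cap V'$ there are maps $\theta_i\to\mathrm{id}$ with $\Phi_i\circ\theta_i=\Phi_i'$.

Read in charts, the $\theta_i$ are transitions. By Lemma \ref{trans} they continue along any path in $V\cap V'$, in steps of definite size. Any limit is conformal and equals the identity on an open set, so it remains the identity. By monodromy, $\theta_i$ is defined on any compact subset of $V\cap V'$ and tends to the identity there. Interpolating between $\theta_i$ and the identity with a cut-off function gives an approximation on $V\cup V'$.

A cube can be assembled from small boxes, two boxes at a time, each pair meeting in a box. So every open subset of $N$ that is diffeomorphic to $\R^n$ has an approximation. The sphere is a union of two such sets meeting in $\R\times\Sp^{n-1}$. The cylinder is a union of two such sets meeting in $\R^2\times\Sp^{n-2}$. Both intersections are simply connected, because $n\geq4$. A small perturbation arranges that $\Phi_i(o)=x_i$.

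For (ii), continue $\theta_i$ in the same way over the simply connected manifold $N$. Being an isometry of $\Phi_i^*g_i$, it maps a compact set into a fixed compact set. The same applies to $\theta_i^{-1}$.
\end{proof}

\section{The proof}

We study the possible limits in turn. If $N=\R^n$ and $m$ is not close to $1$, the charts can be enlarged. Each of the other limits will determine the whole manifold.

\subsection*{Enlarging the charts}

\begin{lem}\label{wide}
For each $\eta\in(0,\frac12)$ there are $p,A$ with the following property. Consider a blow-up sequence with $(p,A)$-charts of size $1$ at all points of $B(x_i,L_i)$, where $L_i\to\infty$.

{\upshape(i)} If $N=\R^n$ and $m\leq1-\eta$, then $r(x_i)\to\infty$.

{\upshape(ii)} If $N$ is a cylinder of radius $a$, then $ca\leq r(x_i)\leq Ca$ for large $i$, where $c,C$ depend only on $n,Q,\eta$.
\end{lem}

\begin{proof}
The constants that define $p$ and $A$ below depend only on $n$ and $\eta$, so there is no circularity.

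\emph{Step 1.} Suppose that, in conformal coordinates centred at $o$ and for large $i$, every domain $\Omega\subset B_{8R}$ satisfies
\begin{equation}\label{iso}
(\vol\Omega)^{(n-1)/n}\leq I\operatorname{area}(\partial\Omega)
\end{equation}
for $\Phi_i^*g_i$, where $I=I(n,\eta)$. We claim that $r(x_i)\geq cR\inf_{B_{2R}}e^w$ for large $i$.

Solve the Dirichlet problem for the conformal Laplacian of $h_i$ with boundary value $1$. Then solve for harmonic coordinates with the standard boundary values. The conformal factor tends to $1$ in $W^{2,q}$, and the coordinates tend to the identity in $W^{3,q}_{\rm loc}$. So we may assume that $h_i$ is scalar-flat and that the coordinates are harmonic, still with $h_i\to\delta$ in $W^{2,q}$ and with \eqref{Hi}.

Apply \eqref{iso} to Euclidean balls and average over the radius. We get
\[
\big(\av_Be^{nw_i}\big)^{1/n}\leq C\big(\av_{2B}e^{(n-1)w_i}\big)^{1/(n-1)} .
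\]
The local form of Gehring's lemma raises the exponent on the left to some $p=p(n,I)>n$. The exponent on the right can be lowered to $1$ \cite[Chapter 3]{HKM}. By \eqref{Hi}, condition (C2) then holds on $B_R$ with $A=A(n,I)$. So $B_R$, rescaled, is a chart of the required size.

\emph{Step 2.} Suppose that a ball of radius $T$ for $\Phi_i^*g_i$ has volume at least $\nu T^n$, and that the concentric ball of radius $10T$ is relatively compact. Then \eqref{iso} holds in the concentric ball of radius $c(n,\nu)T$, with $I=I(n,\nu)$. We recall the standard argument. Let $f$ be supported in the small ball. Integrate $df$ along the geodesics from $y$ to the points of the large ball outside the support. The Bishop--Gromov inequality gives $|f(y)|\leq C\int|df|\,d(y,\cdot)^{1-n}$. Bishop's upper volume bound turns this into a weak $L^{n/(n-1)}$ estimate, which implies \eqref{iso}.

\emph{Step 3.} In case (i), concavity gives $\omega(\rho)\leq\omega(R_1)(R_1/\rho)^{1-\eta}$ for $\rho\leq R_1$. By \eqref{H},
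\[
\int_{B_{R_1}}e^w|x|^{1-n}dx\leq C R_1\omega(R_1)/\eta .
\]
So for large $i$, half of the radii of $B_{R_1}$ have $\Phi_i^*g_i$-length at most $T=C'R_1\omega(R_1)/\eta$. Their outer halves fill a volume at least $c(R_1\omega(R_1))^n$. Step 2 therefore applies with $\nu=c\eta^n$. Now $T\to\infty$ as $R_1\to\infty$, while $B_{8R}$ has bounded diameter. So \eqref{iso} holds on any given $B_{8R}$. Since $R\,\omega(2R)\to\infty$, Step 1 proves (i).

In case (ii), Step 2 applies with $T$ comparable to $a$ and with $\nu$ dimensional. Step 1 on a small coordinate ball gives the lower bound. For the upper bound, take charts of size $\rho$ at $x_i$. In their limit $e^w\geq c\rho$, and $u=e^{(n-2)w/2}$ satisfies
\[
-\Delta_hu=c_na^{-2}e^{2w}u\geq c(\rho/a)^2u\quad\text{on }B_{1/2}.
\]
As $u>0$, the number $c(\rho/a)^2$ is at most the first Dirichlet eigenvalue of $(B_{1/2},h)$.
\end{proof}

\subsection*{Necks and caps}
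We need three auxiliary facts. Put $Z_3=[-3,3]\times\Sp^{n-1}$.

\begin{lem}\label{glue}
There is a dimensional $\eps_0>0$ with the following property. If $F:Z_3\to\Sp^n$ is a smooth embedding with dilatation at most $1+2\eps_0$, then some immersion $Z_3\to\Sp^n$ is conformal for $t\leq-2$ and equal to $F$ for $t\geq2$.
\end{lem}

\begin{proof}
View $Z_3$ as a shell in $\R^n$, and consider embeddings $F_j$ whose dilatations tend to $1$. We use the compactness of normalized quasiconformal embeddings \cite{Va}, and the Gehring--Reshetnyak theorem that $1$-quasiconformal maps are M\"obius. After composing with M\"obius maps, $F_j\to\mathrm{id}$ locally uniformly in the interior.

Let $\lambda\geq0$ be smooth, equal to $0$ for $t\geq1$ and to a small positive constant for $t\leq0$. Let $\zeta$ be a radial mollifier, and put
\[
\widetilde F_j(x)=\int F_j\big(x+\lambda(x)z\big)\,\zeta(z)\,dz .
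\]
We claim that $\widetilde F_j$ is an immersion on $\{|t|\leq2\}$ for large $j$. Where $\lambda=0$ its derivative is that of $F_j$. Take points $y_j$ with $\lambda_j=\lambda(y_j)>0$. After composing with similarities, the maps $z\mapsto F_j(y_j+\lambda_jz)$ subconverge to the identity on $B_2$. Indeed, if $\lambda_j\to0$ the limit is a $1$-quasiconformal embedding of $\R^n$ in $\R^n$, and otherwise there is nothing to prove. Put the derivatives on $\zeta$. The correspondingly normalized derivative of $\widetilde F_j$ at $y_j$ tends to the identity, since $d\lambda$ is bounded and $\int z\,\zeta=0$. This proves the claim.

On $\{-2\leq t\leq0\}$ we have $\widetilde F_j\to\mathrm{id}$ in $C^1$. We cut off to the identity there.
\end{proof}

\begin{lem}\label{smith}
Let $U_0\subset\dots\subset U_{n+1}$ be nonempty $n$-manifolds, each inclusion being null-homotopic. A finite group that acts freely on $U_{n+1}$ and preserves every $U_l$ is trivial.
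\end{lem}

\begin{proof}
Otherwise we may assume that the group $G$ is cyclic of prime order. By induction on $l$, there is an equivariant map from the $l$-skeleton of $EG$ to $U_l$. So the restriction of $H^{n+1}(BG;\mathbb Z/|G|)\neq0$ to the $(n+1)$-skeleton factors through $H^{n+1}(U_{n+1}/G;\mathbb Z/|G|)=0$. But this restriction is injective.
\end{proof}

\begin{lem}\label{bottle}
Let $X$ be a manifold, possibly incomplete, with $\Ric\geq-(n-1)k^2$. Let $\Sigma$ have diameter at most $\sigma$ and a relatively compact $4\sigma$-neighbourhood, and let $d=d(x_0,\Sigma)\geq\sigma$. Suppose that every point of a set $E$ is joined to $x_0$ by a minimizing geodesic that meets $\Sigma$ and has length in $[t_1,t_2]$. Then
\[
\vol E\leq C\,(t_2-t_1)\,(\sigma t_2/d)^{n-1},
\]
where $C$ depends only on $n$ and on an upper bound for $kt_2$.
\end{lem}

\begin{proof}
The parts of these geodesics at distance between $d-\sigma/2$ and $d$ from $x_0$ lie in a ball of radius $3\sigma$. So they fill a volume at most $C\sigma^n$. Along each geodesic, the Jacobian of polar coordinates at the endpoint is at most $C(t_2/d)^{n-1}$ times its value on that part. Integrate over the directions.
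\end{proof}

A \emph{neck of scale $s$} is an embedding $\psi:Z_3\to M$ with dilatation at most $1+\eps_0$, such that $\psi^*g\geq s^2h_0$ and $\diam\psi(Z_3)\leq C_0s$. Here $C_0$ is a dimensional constant, large enough for the two constructions of necks below.

A \emph{cap} is a compact simply connected domain $P$ bounded by the central sphere $\Sigma$ of a neck, with $\psi(\{t\leq0\})\subset P$, such that $P\cup\psi(Z_3)$ has a flat conformal structure for which $\psi$ is conformal. This structure need not be related to $g$. The cap is \emph{$\eta$-thin} if it contains a point at distance at least $s/\eta$ from $\Sigma$.

\begin{lem}\label{thin}
Suppose that $N=\R^n$ and $m>1-\eta>\frac12$. For fixed large $R$ and all large $i$, the set $\Phi_i(\overline B_R)$ is a $C\eta$-thin cap, with $x_i$ as the distant point. The constant $C$ is dimensional.
\end{lem}

\begin{proof}
We first show that $\Phi_i$ is injective on compact sets. By Proposition \ref{asym}, $\Gamma$ consists of Euclidean motions with $|\theta(0)|\leq C_1$. Let $G_i$ be the set of germs $\theta$ at $0$ with $\Phi_i\circ\theta=\Phi_i$ and $|\theta(0)|\leq C_1+1$. It is finite. By Lemma \ref{approx}(ii), for large $i$ its elements extend to any fixed ball and are close to elements of $\Gamma$. So are their products and inverses, and hence $G_i$ is a group. It acts freely, since an element with a fixed point is the identity. Lemma \ref{smith}, applied to the $G_i$-orbits of $n+2$ concentric balls of widely spaced radii, shows that $G_i$ is trivial. Lemma \ref{approx}(ii) now gives injectivity.

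Put $\psi(t,\xi)=\Phi_i(Re^t\xi)$. Its dilatation tends to $1$, and $\psi^*g_i\geq s^2h_0$ with $s=cR\,\omega(R)$. By \eqref{riesz} and \eqref{morrey}, its image has diameter at most $CR\,\omega(R)$. So $\psi$ is a neck. Finally $d(x_i,\Sigma)\geq c\int_1^R\omega(2\rho)\,d\rho$, and this is at least $c'R\,\omega(R)/\eta$ by \eqref{depth}.
\end{proof}

To follow a cap outwards we need limits at the scale of its neck. At that scale there is a lower volume bound.

\begin{lem}\label{noncol}
A blow-up sequence with $\vol B(x_i,1)\geq\nu>0$ is regular, and the charts can be chosen injective.
\end{lem}

\begin{proof}
Fix $L$. Balls of radius $\rho\leq1$ centred in $B(x_i,L+1)$ have volume at least $\nu'\rho^n$, with $\nu'=\nu'(n,\nu,L)$. Choose $\eta$ small in terms of $\nu'$, and take $p,A$ from Lemma \ref{wide}.

Suppose that $r$ tends to $0$ along a sequence of points in $B(x_i,L)$. By the usual point selection, there are $y_i\in B(x_i,L+1)$ and $L_i\to\infty$ such that $r(y_i)\to0$ and $r\geq r(y_i)/2$ on $B(y_i,L_ir(y_i))$. Rescale so that $r(y_i)=3$. The new blow-up sequence satisfies the hypothesis of Lemma \ref{wide}, and $\vol B(y_i,R)\geq\nu'R^n$ for each fixed $R$ and large $i$.

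If its limit is a sphere or a cylinder, the volume of these balls grows at most linearly in $R$. If it is $\R^n$, then $m>1-\eta$ by Lemma \ref{wide}(i). Lemmas \ref{thin} and \ref{bottle} then bound the volume by a constant plus $C\eta^{n-1}R^n$, with $C$ dimensional. Each case is impossible for small $\eta$. So the sequence is regular.

Now suppose that one of these charts identifies two distinct points $y,y'\in B_\rho$, and let $\tau$ be the transition. Its iterates are transitions, so they are uniformly Lipschitz and $|\tau^{j+1}y-\tau^jy|\leq C\rho$. By \eqref{mult} and the lower volume bound, the number of distinct points $\tau^jy$ in $B_{1/2}$ is bounded. If $\rho$ is small, $\tau$ therefore generates a finite group acting freely, and the orbit of $y$ has diameter at most $C\rho$. Apply Lemma \ref{smith} to the orbits of the balls $B(y,C_1^{l+1}\rho)$, for $0\leq l\leq n+1$ and $C_1$ large. This is a contradiction. So the charts are injective on a ball of definite radius.
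\end{proof}

With injective charts, the usual proof of the Cheeger--Gromov compactness theorem applies \cite[Chapter 11]{Pe}. The quotient $Y=U/\Psi$ is a manifold, with universal cover $N$. There are approximations $\Phi_i$ that embed any given compact subset of $Y$ in $M_i$ for large $i$. Each ball $B(x_i,L)$ lies in the image of a fixed compact set.

\begin{prop}\label{cap}
There is $\eta_0=\eta_0(n,Q,D)>0$ such that any $M\in\M$ containing an $\eta_0$-thin cap is diffeomorphic to a spherical space form.
\end{prop}

\begin{proof}
Let $P_0$ be an $\eta$-thin cap, with distant point $x_0$. Call a cap $P\supset P_0$ \emph{admissible} if it is $P_0$, or if its neck is disjoint from $P_0$. In the second case, let $s$ be its scale and let $d=d(x_0,\partial P)$. Apply Lemma \ref{bottle} with $\Sigma=\partial P_0$ and with $E$ the neck of $P$. It gives
\[
cs^n\leq Cs\,\big(\eta(d+C_0s)\big)^{n-1}.
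\]
For small $\eta$ we get $s\leq C\eta d\leq C\eta D$. So every admissible cap is $C\eta$-thin and has scale at most $C\eta D$.

We claim that, if $\eta$ is small, one of the following holds for each admissible cap $P$:
\begin{itemize}
\item[(a)] $M$ is diffeomorphic to a spherical space form;
\item[(b)] $\diam(M\setminus P)>4C_0s$, and $P$ lies in a cap whose neck is disjoint from $P$ and from the neck of $P$.
\end{itemize}
This implies the proposition. If (a) fails, iterating (b) gives infinitely many disjoint necks, whose scales must tend to $0$. Eventually the central sphere lies in an embedded geodesic ball of radius $2C_0s$, and one of its two sides lies in that ball. This side does not contain $P_0$, so it is $M\setminus P$. That contradicts (b).

To prove the claim, take counterexamples $P_i\subset M_i$ with $\eta_i\to0$. Rescale so that $s=1$, and put the base point on $\partial P_i$. This is a blow-up sequence to which Lemma \ref{noncol} applies. Let $Y$ be its limit. It is noncompact, because the depth of $P_i$ tends to infinity.

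The necks $\Phi_i^{-1}\circ\psi_i$ lie in a fixed compact subset of $Y$. They lift to embeddings in $N\subset\Sp^n$ with dilatation at most $1+2\eps_0$. By Lemma \ref{glue}, the flat conformal structure of the cap can be joined across the neck to the one transported from $Y$. Let $S_i=\Phi_i^{-1}(\partial P_i)$, and let $O_i$ be the closure of $M_i\setminus P_i$.

Suppose first that $O_i$ has bounded diameter. Then $O_i$ is the image of a compact domain $O\subset Y$ bounded by $S_i$, and so $M_i$ has a flat conformal structure. By van Kampen's theorem, $\pi_1(M_i)=\pi_1(O)$, and this group injects into $\pi_1(Y)$. A lift of $O$ to $N$ has $|\pi_1(O)|$ boundary spheres. They cut off disjoint unbounded pieces of $N$. Since $N$ has at most two ends, $|\pi_1(M_i)|\leq2$. Kuiper's theorem \cite{Ku} then gives (a).

Suppose next that $\diam O_i\to\infty$. The spheres $S_i$ stay in a fixed compact set, so for large $i$ the sphere $S_i$ separates $Y$ into two unbounded pieces. Each lift of $S_i$ does the same in $N$. Hence $N$ is a cylinder, of radius $a$ say. As $Y$ has two ends, its deck group is finite and preserves the ends of $N$. The lifts of $S_i$ are disjoint and separate these ends, so they are linearly ordered. The deck group permutes them freely and preserves the order. It is therefore trivial, and $Y=N$.

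Take a translate of $Z_3$ far out in $Y$, on the side of $O_i$. By \eqref{Hi} and \eqref{riesz}, the restriction of $\Phi_i$ to it is a neck of scale $ca$ for large $i$. The region between the two central spheres is simply connected, and it carries the flat structure of $Y$. Adding it to $P_i$ gives a cap as in (b). Both cases contradict the choice of $P_i$.
\end{proof}

\subsection*{Spheres and cylinders}
Fix $\eta<\frac12$ so small that the caps given by Lemma \ref{thin} are $\eta_0$-thin. From now on $p,A$ are those of Lemma \ref{wide} for this $\eta$.

\begin{prop}\label{main}
There is $r_0=r_0(n,Q,D)>0$ such that every $M\in\M$ is in case 1 or 2 of Theorem \ref{A}, or satisfies $r>r_0$ everywhere.
\end{prop}

\begin{proof}
Suppose that the manifolds $M_i\in\M$ are in neither case, and that $\inf r\to0$. Rescale so that $\inf r=2$, and choose $x_i$ with $r(x_i)\leq3$. Every point is now the centre of a chart of size $1$. Consider the limit $N$ at any points $y_i$ for which $r(y_i)$ is bounded. It is not $\R^n$, by Lemma \ref{wide}(i), Lemma \ref{thin} and Proposition \ref{cap}.

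\emph{Step 1: $N$ is not the sphere.} If it is, $\Phi_i:\Sp^n\to M_i$ is a covering. Let $G_i$ be its deck group. The group $\Gamma$ is compact, because it preserves a finite measure without atoms. So it preserves a round metric $h_*$ in the conformal class. Choose $h_i$ conformal to $\Phi_i^*g_i$ with $h_i\to h_*$ in $W^{2,q}$. By Lemma \ref{approx}(ii), the metrics $\gamma^*h_i$, $\gamma\in G_i$, tend uniformly to $h_*$ in $C^\alpha$. They are conformal to each other, so their supremum is a $G_i$-invariant metric with the same limit. Smoothing it on $M_i$, we get smooth invariant metrics that tend to $h_*$ in a H\"older norm.

For these metrics, the eigenfunctions with eigenvalues near $n$ span a space of dimension $n+1$, on which $G_i$ acts orthogonally. Evaluation, followed by normalization, is an equivariant map from $\Sp^n$ to the unit sphere of the dual space. By Schauder estimates it is $C^1$-close to an isometry, so it is a diffeomorphism. Thus $M_i$ is in case 1, a contradiction.

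\emph{Step 2: construction of a tube.} All these limits are therefore cylinders. Fix $p'\in(n,p)$. An \emph{$\eps$-cylinder of radius $a$ at $y$} is an immersion $\psi$ of $[-1/\eps,1/\eps]\times\Sp^{n-1}$, with $y\in\psi(\{t=0\})$, such that
\[
\psi^*g_i=a^2e^{2f}h,\qquad \|h-h_0\|_{W^{2,q}}+\|e^f-1\|_{L^{p'}}\leq\eps,\qquad e^f\geq c .
\]
Here $c$ is the dimensional constant that comes from \eqref{Hi}. Let $r_1\geq3$ be fixed. Arguing by contradiction and using Lemma \ref{wide}(ii), we find $\eps_i\to0$ such that every $y\in M_i$ with $r(y)\leq r_1$ has an $\eps_i$-cylinder whose radius lies in $[c',C'r_1]$. At $x_i$ we may take a radius $a_0\leq3C'$.

Suppose that two of these cylinders overlap at bounded distance from their centres. The proof of Lemma \ref{trans} applies to them, after a local scalar-flat normalization. So the transitions subconverge in $W^{3,q}_{\rm loc}$ to conformal maps that preserve the limit metrics. Consequently, uniformly as $i\to\infty$, the ratio of the two radii tends to $1$ and the transition is close to an isometry of $Z$.

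Let $a_1$ be a large multiple of $a_0$, to be fixed below. By Lemma \ref{wide}(ii) we can choose $r_1$ so that, for large $i$, we have $r\leq r_1$ on $\psi(Z_3)$ whenever $\psi$ is one of these cylinders and has radius at most $a_1$.

Start from the cylinder $\psi_0$ at $x_i$. As long as $\psi_j$ has radius at most $a_1$, choose $\psi_{j+1}$ at a point of $\psi_j(\{t=3\})$. Normalize it by an isometry of $Z$, so that the transition is close to a translation. Do the same in the negative direction. If the process stops on one side, keep the whole outer half of the last cylinder. Interpolating between the transitions and the translations, we get an immersion
\[
\Theta:J\times\Sp^{n-1}\to M_i ,
\]
where $J$ is an interval. The metric $\Theta^*g_i$ is conformal to a metric $h$ that is $W^{2,q}$-close to $h_0$ on every unit slab. A unit slab where the radius is $a$ has diameter at most $Ca$ and volume at least $ca^n$.

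\emph{Step 3: the process never stops.} Let $\Sigma=\{t=0\}$. Let $d_*$ be the distance in the tube from $\Sigma$ to the nearest stopping place. Consider a unit slab $E$, with radius $a$, at distance $d\leq\min(d_*,\diam M_i)$ from $\Sigma$. We claim that $a\leq C_2a_0$ for large $i$, with $C_2$ independent of $a_1$.

This is clear if $d$ is bounded, since the radius varies slowly. Otherwise take a point at distance $d$ on the other side of $\Sigma$. Minimizing geodesics from this point to $E$ exist, because the tube extends far beyond the stopping places compared with its radius. They cross $\Sigma$ and have length at most $3d$. Since $k_id\leq D$, Lemma \ref{bottle} gives $ca^n\leq Ca\,a_0^{n-1}$. This is the claim.

Choose $a_1=2C_2a_0$. Then $d_*>\diam M_i$. By lifting geodesics, every point of $M_i$ is the image of a point of the tube where the radius is at most $C_2a_0$. Overlapping cylinders have nearly equal radii, so the radius never exceeds $a_1$. Hence $J=\R$. The metric $\Theta^*g_i$ is complete, and so $\Theta:Z\to M_i$ is a covering.

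\emph{Step 4: the deck group $G$ is conjugate to a group of isometries.} On every unit slab, each element of $G$ is close to an isometry of $Z$. As in Step 1, we get a smooth $G$-invariant metric that is uniformly H\"older-close to $h_0$. We use this metric from now on.

The subgroup $G^+$ that preserves the ends of $Z$ surjects onto $\mathbb Z$ with finite kernel. So $b_1(Z/G^+)=1$. A nonzero harmonic $1$-form on $Z/G^+$ lifts to $df$, where $f$ is harmonic and $f\circ\gamma=\pm f+{\rm const}$ for $\gamma\in G$. Normalize $f$ by $\sup|df|=1$.

Recentred at arbitrary points, the functions $f$ subconverge in $C^1$ as $i\to\infty$. The limits are harmonic on $(Z,h_0)$ and have bounded gradient, so they are affine in $t$. Their slope is determined by the flux of $df$, which is the same through all cross-sections. At points where $|df|=1$ the limiting slope is $\pm1$. So, up to sign, $df-dt\to0$ uniformly. The level sets of $f$ are therefore spheres whose metrics are H\"older-close to the round one.

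On each level set, take the span of the eigenfunctions with eigenvalues near $n-1$, with the $L^2$ inner product. These spaces form a $G$-equivariant Euclidean vector bundle of rank $n$ over $\R$. It has a $G$-invariant metric connection: differentiate along $\nabla f/|\nabla f|^2$, project orthogonally, and take the metric part of the resulting connection. As in Step 1, normalized evaluation is an equivariant diffeomorphism from $Z$ onto the unit sphere bundle of the dual. Parallel transport identifies this bundle with $\R\times\Sp^{n-1}$, on which $G$ now acts isometrically. So $M_i$ is in case 2, a contradiction.
\end{proof}

\subsection*{End of the proof of Theorem \ref{A}}
Suppose that $M$ is in neither of the first two cases. By Proposition \ref{main} there are finitely many charts $\varphi_j$ of size $r_0$ such that the sets $\varphi_j(B_{1/4})$ cover $M$. Write $\varphi_j^*g=e^{2w_j}h_j$. Let $\chi$ be a cut-off function supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. Define a conformal metric by
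\[
\hat g_x=\max\big\{\chi(y)^2e^{-2w_j(y)}\ :\ j\geq1,\ \varphi_j(y)=x\big\}\;g_x .
\]
By \eqref{holder}, $\hat g\leq Cr_0^{-2}g$.

On $B_{1/2}$ we have $\varphi_j^*\hat g=Fh_j$, where $F$ is the maximum of $(\chi\circ\tau)^2e^{2f_\tau}$ over the transitions $\tau$ from the $j$th chart. By Lemma \ref{trans}, $F$ is uniformly Lipschitz and is bounded above and below. These bounds do not depend on the multiplicity of the charts. Hence $\varphi_j^*\hat g$ is uniformly bounded in $W^{1,P}$ for some $P>n$. We may approximate $\hat g$ by a smooth metric with the same properties. Solving the Dirichlet problem on small balls then gives immersed $\hat g$-harmonic charts of definite size at every point, in which $\hat g$ is close to $\delta$ and is uniformly bounded in a H\"older norm.

The smoothing theorem of Petersen, Wei and Ye \cite[Theorem 1.1]{PWY} states that a complete metric with such charts (that is, with bounded weak harmonic $C^{0,\alpha}$ norm) lies within a factor $e$ of a metric whose sectional curvature is bounded in terms of the same data. A fixed multiple of that metric is the required $g'$. \qed

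\begin{rem}
The assumption $n\geq4$ is used twice: for the ellipticity in Lemma \ref{limchart}, and for the simple connectivity of $\Sp^{n-2}$ in Lemma \ref{approx}. The assumption $Q>n/2$ is used in \eqref{weyl} and in the choice of $q$. Our proof says nothing about the endpoint $Q=n/2$.
\end{rem}

\appendix
\section{Weak metrics with nonnegative Ricci curvature}

In conformal coordinates, a weak metric with $\Ric\geq0$ satisfies
\begin{equation}\label{weak}
(n-2)\,\partial^2v+\Big(\Delta v-(n-1)\frac{|dv|^2}{v}\Big)\delta\geq0,\qquad v=e^{-w}.
\end{equation}
The trace shows that $v$ is subharmonic, and we take its upper semicontinuous representative. The function $(v,\xi)\mapsto|\xi|^2/v$ is convex. So \eqref{weak} is preserved by mollification, by adding positive constants, and by locally bounded $L^1_{\rm loc}$ limits. In particular $w$ is locally an increasing limit of smooth functions that define metrics with $\Ric\geq0$.

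For a smooth metric, $\Scal\geq0$ says that $u=e^{(n-2)w/2}$ is superharmonic. The inequality $\Ric(\nabla w,\nabla w)\geq0$ says that $w$ is $n$-superharmonic \cite{MQ}. Both properties pass to increasing limits \cite{HKM}. We use three consequences.

First, the weak Harnack inequality for $u$ gives a dimensional $C$ such that
\begin{equation}\label{H}
\av_{2B}e^w\leq C\inf_Be^w
\end{equation}
whenever $4B$ lies in the coordinate domain.

Second, the functions $c-b\log|x-y|$ are $n$-harmonic. By comparison with them, $\min_{|x-y|=\rho}w$ is concave in $\log\rho$ on any annulus. On a ball, this minimum equals $\inf_{B(y,\rho)}w$.

Third, suppose that $w\geq c-b\log|x|$, with $b\neq0$, on a connected open subset of $\R^n\setminus\{0\}$, and that equality holds at one point. Then equality holds everywhere. This follows from Hopf's barrier argument, since the $n$-Laplacian is uniformly elliptic near a function without critical points.

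\begin{prop}\label{class}
Let $N$ have a conformal immersion into $\Sp^n$ and a complete weak metric with $\Ric\geq0$. Then $N$ is conformal to $\Sp^n$ or to $\R^n$, or is isometric to a cylinder $(Z,a^2h_0)$. In the case of $\R^n$ we have $\int^\infty\omega=\infty$, and hence $m\leq1$.
\end{prop}

\begin{proof}
We first find a smooth complete conformal metric with $\Scal\geq0$. The weak metric is lower semicontinuous, so it is an increasing limit of continuous metrics. The distances across any compact shell converge. Hence there is a complete continuous conformal metric strictly below it.

The measure $-\Delta u$ is conformally covariant. Write it as a locally finite sum of nonnegative measures with compact supports in coordinate balls. Successively replace, in $u$, the Newtonian potential of each of them by a radial mollification of that potential. Each step changes $u$ only on a compact set. By Dini's lemma it keeps the metric above the continuous one, if the radius of mollification is small. The result is smooth and complete, and has $\Scal\geq0$.

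We now use the Liouville theorem of Schoen and Yau \cite{SY}, completed in \cite{LUY,CL}: a conformal map to $\Sp^n$ from a complete manifold with $\Scal\geq0$ is injective, and the boundary of its image has zero Newtonian capacity. So $N=\Sp^n\setminus\Lambda$, where $\Lambda$ has zero capacity. The original function $u$ extends superharmonically across $\Lambda$.

Let $y\in\Lambda$. Almost every ray ending at $y$ starts in $N$, and it has infinite length. Averaging over the rays and using \eqref{H}, we get
\[
\int_0^1\inf_{B(y,\rho)}e^w\,d\rho=\infty .
\]
In particular $w\to+\infty$ at every point of $\Lambda$. So $\Lambda$ does not affect the comparison with $c-b\log|x|$. If $\infty\in\Lambda$, the same argument gives $\int^\infty\omega=\infty$.

It remains to consider the case where $\Lambda$ contains two points, say $0$ and $\infty$. The function $\mu(t)=t+\min_{|x|=e^t}w$ is concave on $\R$, and $\int e^\mu dt$ diverges at both ends. So $\mu$ is a constant $c$. Then $w\geq c-\log|x|$, with equality somewhere, and hence everywhere on $N$. Since $w\to\infty$ on $\Lambda$, we conclude that $\Lambda=\{0,\infty\}$ and that the metric is cylindrical.
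\end{proof}

The last statement is a weak form of the asymptotics of \cite{MQ}, extended to singular metrics.

\begin{prop}\label{asym}
Suppose that $N=\R^n$ and $m>\frac12$. There are dimensional constants $c,C$ such that, for large $R$,
\begin{equation}\label{morrey}
\av_{B(y,\rho)}e^w\leq C\omega(R)\,(R/\rho)^{1/4}
\end{equation}
whenever $e^{-4}R\leq|y|\leq e^4R$ and $\rho\leq cR$. Moreover
\begin{equation}\label{depth}
\liminf_{R\to\infty}\frac1{R\,\omega(R)}\int_1^R\omega(\rho)\,d\rho\geq\frac1{1-m},
\end{equation}
and $\Gamma$ consists of Euclidean motions with $|\theta(0)|$ bounded.
\end{prop}

\begin{proof}
Put $v_R(x)=\omega(R)\,v(Rx)$. By concavity, $\sup_{B_\rho}v_R=\omega(R)/\omega(R\rho)\to\rho^m$ as $R\to\infty$. Fatou's lemma gives \eqref{depth}.

The subharmonic functions $v_R$ subconverge in $L^1_{\rm loc}$ to a solution $v_\infty\leq|x|^m$ of \eqref{weak}. By Hartogs' lemma, equality holds at some point of the unit sphere. Hence $v_\infty=|x|^m$. The suprema of $v_R$ over balls of fixed radius then converge to those of $|x|^m$, locally uniformly in the centre.

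So there is a dimensional $\rho_0$ such that, for large $R$ and $e^{-4}\leq|y|\leq e^4$,
\[
c\leq\sup_{B(y,\rho_0)}v_R,\qquad \sup_{B(y,2\rho_0)}v_R\leq2^{1/4}\sup_{B(y,\rho_0)}v_R .
\]
The logarithm of this supremum is convex in the logarithm of the radius. Therefore $\sup_{B(y,\rho)}v_R\geq c\rho^{1/4}$ for all $\rho\leq\rho_0$. With \eqref{H}, this proves \eqref{morrey}.

An element $\theta\in\Gamma$ is a similarity that preserves the measure $e^{nw}dx$. This measure is locally finite, has no atoms and has full support. So $\theta$ has ratio $1$, and it preserves $w$. If $R=|\theta(0)|$ is large, \eqref{morrey} gives $\av_{B_1}e^w\leq C\omega(R)R^{1/4}$. The right side tends to $0$ as $R\to\infty$, because $m>\frac12$. Hence $|\theta(0)|$ is bounded.
\end{proof}

\end{document}
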